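\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\p}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\cl}[1]{\langle #1\rangle}

\title[Retract rational quartic double spaces]{Reflections on curves of genus one and\\ the retract rationality of quartic double spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\footnotetext{Mathematics Classification Number: 14E08, 14M20, 14J45, 14G05.}
\footnotetext{Keywords: Quartic double spaces, retract rationality, $R$-equivalence.}

\begin{abstract}
We construct smooth double covers of $\p^n$, branched along a quartic, which are retract rational, for every even $n\ge 6$. For every $n\ge 5$, we construct such covers which are $\A^1$-connected. The proofs rest on two operations on $R$-equivalence classes, both induced by the group law on curves of genus one.
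\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The existence problem}

This paper is about the positive side of the rationality problem for \emph{quartic double spaces}. These are the double covers
$$
V:\quad u^2=f(v_0,\dots,v_n)
$$
of $\p^n$, where $f$ is a nonsingular quartic form and $u$ has weight two.

A smooth projective variety $X$ over a field $k$ is \emph{retract rational} \cite{Sa} if its identity is the composite of two rational maps $X\dra\A^M\dra X$, the second being defined at the image of the generic point of $X$. It is \emph{universally $R$-trivial} if, for every extension $L$ of $k$, the set $X(L)$ is a single class for $R$-equivalence, that is, for linkage by chains of rational curves over $L$. This is the same as being $\A^1$-connected \cite{AsM}. We have
$$
\text{stably rational}\ \Rightarrow\ \text{retract rational}\ \Rightarrow\ \text{universally $R$-trivial}.
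$$

Quartic double spaces are the del Pezzo manifolds of degree two. Over the complex numbers, del Pezzo manifolds of degree at least four are rational. In degree three, rational smooth cubics of even dimension are classical, and Tschinkel and Zhang \cite{TZ} recently found stably rational ones in every dimension at least three. In degree two, $V$ is unirational for $n\ge2$ (see \cite{DKZ}), but the finer results for $n\ge 3$ are negative. No smooth quartic double solid is rational \cite{Vo1}. The very general $V$ is not universally $R$-trivial for $n=3$, by Voisin's degeneration \cite{Vo2} to the example of Artin and Mumford \cite{AM}, and for $n=4$, by Hassett, Pirutka and Tschinkel \cite{HPT}. To our knowledge, the following has remained open.

\begin{problem}\label{problem}
Is there a smooth quartic double space of dimension at least three which is retract rational, or at least universally $R$-trivial?
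\end{problem}

We answer both questions in the affirmative.

\subsection{Chords and reflections}

Two rational maps are used throughout. On a cubic hypersurface, the \emph{chord} through two points has a third point of intersection. On a quartic double space, two general points $p,q$ lie on a curve of genus one, the preimage of a line, and we may form the \emph{reflection} $2p-q$ of $q$ in $p$. Up to the covering involution, these reflections are the ones which Dvorsky, Kaliman and Zaidenberg \cite{DKZ} use to prove that $V$ is elliptic in the sense of Gromov.

Both maps induce everywhere defined operations on $R$-equivalence classes, which we write $a\circ b$ and $a*b$ respectively. We denote the covering involution of $V$ by $\iota$, and we set
$$
m(a):=(\iota a)*a .
$$
This map plays the role of multiplication by $-3$.

\subsection{Manin's technique, inside the fibres and across them}

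The operation $\circ$ was introduced and studied by Manin \cite{Ma}. It allows one to speak of the multiples of a class on a cubic, once an origin $o$ is chosen. If $V$ contains a linear space, projecting from it makes $V$ birational to a fibration in cubic hypersurfaces, so Manin's technique applies inside the fibres.

We choose $f$ so that every class in a fibre is killed by $9$, and we then remove this $3$-primary torsion in two ways. In even dimension, we arrange for the generic fibre to contain a line. In arbitrary dimension, we use the operation $*$, which moves points from one fibre to another.

\subsection{Inside the fibres}

We need two auxiliary facts on cubics, which are proved in \S\ref{cubes} and \S\ref{retractions}.

\begin{pro}
Let $L$ be a field of characteristic zero containing a primitive cube root of unity. Let $S$ be a smooth cubic hypersurface over $L$ with equation
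$$
F+c_1X_1^3+c_2X_2^3+c_3X_3^3=0,
$$
where $F$ is a form in the other variables. Take as origin the class $o$ of an $L$-point with $X_1=X_2=X_3=0$. Then $9x=o$ for every class $x$. If $S$ contains an $L$-line through this point, then $o$ is the only class.
\end{pro}

\begin{pro}
In characteristic zero, a universally $R$-trivial smooth cubic hypersurface of dimension at least two is retract rational.
\end{pro}

\subsection{Across the fibres}

Suppose that $f=f_1+f_2+f_3$, where the $f_i$ are forms in three disjoint nonempty sets of variables. Changing the signs of the variables of $f_i$ defines an involution $\rho_i$ of $V$. The following statement is proved in \S\ref{reflections}.

\begin{pro}
Let $e$ be a class on $V$ which is fixed by $\iota$ and by the $\rho_i$. Then $m(a)=e$ implies $a=e$.
\end{pro}

The reason is that a reflection does not change when its centre is translated by a point of order two. This forces $\iota,\rho_1,\rho_2,\rho_3$ to act in the same way on $m^{-1}(e)$, while $\rho_1\rho_2=\rho_3$.

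\subsection{The main theorem}

These three statements lead to the following answer to Problem \ref{problem}. We set
$$
f_0:=y_1(x_1^3+y_1^3)+y_2(x_2^3+y_2^3)+y_3(x_3^3+y_3^3).
$$

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero containing a primitive cube root of unity, and let $h$ be any nonsingular quartic form over $k$ in $r\ge0$ variables.

(i) The smooth quartic double space
$$
u^2=f_0+h(z_1,\dots,z_r),
$$
of dimension $5+r$, is universally $R$-trivial.

(ii) The smooth quartic double space
$$
u^2=w^4+f_0+h(z_1,\dots,z_r)-h(z'_1,\dots,z'_r),
$$
of dimension $6+2r$, is retract rational over $k$.
\end{thm}

For instance, the sixfold $u^2=w^4+f_0$ is retract rational over $\Q(\sqrt{-3})$. Since $h$ is arbitrary, every smooth quartic double space over $k$ is a linear section of a retract rational one.

Our method gives no example in dimension three or four. We do not know whether the varieties in (i) are all retract rational, nor whether any of our examples is stably rational.

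\subsection{The case of zero-cycles}

Equations with separated variables have been used before to prove the universal triviality of ${\rm CH}_0$, which is a consequence of universal $R$-triviality. Colliot-Th\'el\`ene \cite{CT} did this for almost diagonal cubics, and Fiammengo and L\"uders \cite{FL} for Fermat hypersurfaces of prime degree $d$ and dimension at least $2d-4$. Exploiting diagonal automorphisms, and playing coprime torsion bounds against each other, are familiar ideas in that setting. However, a rationally connected variety with universally trivial ${\rm CH}_0$ need not be universally $R$-trivial \cite[Theorem 1.3]{FL}. This is why we work with points, and never with zero-cycles.

\subsection{The base field}

All fields have characteristic zero, and varieties are quasi-projective and geometrically integral. The characteristic is used for resolution of singularities and for Bertini's theorem. The cube root of unity is needed only for Proposition \ref{nine}.

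\section{Classes and rational maps}\label{classes}

This section recalls how rational maps act on $R$-equivalence classes. The material is known, see \cite{CTS} and \cite{KS}; we include proofs because we use it at points of indeterminacy.

We fix a field $L$. Two $L$-points of a smooth projective variety $X$ are \emph{directly linked} if they are images of $L$-points under one morphism $\p^1_L\to X$, and $R$-equivalence is the equivalence relation so generated. We write $\cl X:=X(L)/R$, and $[p]$ for the class of $p$. Note that $\cl{X\times Y}=\cl X\times\cl Y$.

\begin{lemma}\label{functor}
Each rational map $\phi:X\dra Y$ of smooth projective varieties induces a map $\phi_*:\cl X\to\cl Y$, in such a way that

(i) $\phi_*[p]=[\phi(p)]$ if $\phi$ is defined at $p$;

(ii) $(\psi\phi)_*=\psi_*\phi_*$ if $\psi$ is defined at the image of the generic point of $X$.
\end{lemma}

\begin{proof}
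Call \emph{tower} a composite of blow-ups with smooth centres. For one such blow-up, the fibre over a point with values in any field is a projective space. Hence $L$-points lift, two lifts of one point are linked, and morphisms from $\p^1_L$ lift. Thus a tower induces a bijection on classes.

By Hironaka, there is a tower $b:X'\to X$, which is an isomorphism over the domain of $\phi$, such that $\phi b$ is a morphism. We set $\phi_*:=(\phi b)_*b_*^{-1}$, and (i) is clear. Any other tower $X''\to X$ resolving $\phi$ gives the same map, as one sees by resolving $X'\dra X''$ with a further tower.

For (ii), resolve $\psi$ by a tower $Y'\to Y$ which is an isomorphism over the domain of $\psi$. Then $\phi$ lifts to $X\dra Y'$. Resolving this lift reduces us to the case of morphisms.
\end{proof}

The next lemma is the form in which we apply this to our two operations.

\begin{lemma}\label{operation}
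Let $X$ be smooth and projective, and let $\mu:X\times X\dra X$ be a rational map. Let $\Gamma$ be a smooth variety with a birational morphism $(\nu_1,\nu_2):\Gamma\to X\times X$, such that $\mu(\nu_1,\nu_2)$ extends to a morphism $\nu:\Gamma\to X$. Then, for any rational map $g$ from a smooth projective variety $Z$ to $\Gamma$, and any $c\in\cl Z$, we have
$$
(\nu g)_*c=\mu_*\big((\nu_1g)_*c,\ (\nu_2g)_*c\big).
$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{functor} (ii) on a smooth projective compactification of $\Gamma$. The compositions are allowed, because $(\nu_1,\nu_2)$ is dominant and $g$ takes its values in $\Gamma$.
\end{proof}

Taking for $Z$ a point, we may compute $\mu_*$ at any $L$-point of $\Gamma$. Taking for $Z$ a power of $X$, we turn identities between generic points into identities between all classes.

\begin{lemma}\label{generic}
Let $X$ be smooth and projective over $k$. If the generic point of $X$ is $R$-equivalent over $k(X)$ to a $k$-point, then $X$ is universally $R$-trivial.
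\end{lemma}

\begin{proof}
Two directly linked $k(X)$-points are the restrictions to $X\times\{0\}$ and $X\times\{\infty\}$ of a rational map $X\times\p^1\dra X$, which is defined at the generic points of these two divisors. By Lemma \ref{functor}, they induce the same self-map of $X(L)/R$, for any extension $L$ of $k$. Hence the identity of this nonempty set is a constant map.
\end{proof}

\section{Cubics with three cubes}\label{cubes}

Here $S$ is a smooth cubic hypersurface of dimension at least two over $L$, and $\mu:S\times S\dra S$ sends two points to the third point of their chord. For $a,b\in\cl S$, we set $a\circ b:=\mu_*(a,b)$.

Let $\Gamma$ be the variety of triples $(\ell,p,q)$, where $\ell$ is a line not contained in $S$ and the divisor $\ell\cdot S$ contains $p+q$. It is open in the blow-up of the diagonal of $S\times S$, and the residual point is a morphism $\Gamma\to S$. So Lemma \ref{operation} applies. In particular,
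\begin{equation}\label{chord}
[p]\circ[q]=[q']\quad\text{whenever}\quad \ell\cdot S=p+q+q'.
\end{equation}
The identities $a\circ b=b\circ a$ and $a\circ(a\circ b)=b$ hold for generic points, hence for all classes. For the same reason, linear automorphisms of $S$ preserve $\circ$. The following lemma is a form of Manin's results in \cite[Chapters I and II]{Ma}.

\begin{lemma}\label{manin}
Let $Q\subset\cl S$ be generated under $\circ$ by three classes $o,a,b$. Then $x+y:=o\circ(x\circ y)$ is an abelian group law on $Q$ with zero $o$, and we have $x\circ y=(o\circ o)-x-y$.
\end{lemma}

\begin{proof}
The three components of the generic point of $S^3$ span a plane which cuts out a smooth cubic curve. Any word $\mathbf w$ in three letters can be evaluated at these three points by chords and tangents on this curve. This gives a rational map $\phi_{\mathbf w}:S^3\dra S$. If $\mathbf w=\mathbf w_1\circ\mathbf w_2$, the last chord or tangent, together with $\phi_{\mathbf w_1}$ and $\phi_{\mathbf w_2}$, is a rational map to $\Gamma$. By Lemma \ref{operation} and induction, $(\phi_{\mathbf w})_*(o,a,b)$ is the class $\mathbf w(o,a,b)$. Therefore the identity
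$$
(x\circ y)\circ(z\circ t)=(x\circ z)\circ(y\circ t),
$$
which is true on a smooth plane cubic, is true on $Q$. It gives
$$
(x+y)\circ z=\big(o\circ(x\circ y)\big)\circ\big((y\circ z)\circ y\big)=(y+z)\circ x,
$$
whence associativity. The relations $x+o=x$, $\ x+(x\circ(o\circ o))=o$ and $(x+y)+(x\circ y)=o\circ o$ are immediate.
\end{proof}

Once $o$ is fixed, the multiples of a class $x$ are given by words in $o$ and $x$. So they do not depend on $Q$, and their formation commutes with the linear automorphisms which fix $o$.

\begin{pro}\label{nine}
Suppose that $L$ contains a primitive cube root of unity $\omega$, and that $S$ has equation
$$
F+c_1X_1^3+c_2X_2^3+c_3X_3^3=0,
$$
where $F$ is a form in the other variables. Let $o$ be the class of an $L$-point with $X_1=X_2=X_3=0$.

(i) We have $9x=o$ for every $x\in\cl S$.

(ii) If $S$ contains an $L$-line through this point, then $\cl S=\{o\}$.
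\end{pro}

\begin{proof}
(i) Let $\sigma_i$ be the automorphism which multiplies $X_i$ by $\omega$. It fixes $o$. Let $p$ be the generic point of $S$. The points $p,\sigma_1p,\sigma_1^2p$ are cut out by a line, so that $a\circ\sigma_1a=\sigma_1^2a$ for every class $a$. Thus a class $a$ fixed by $\sigma_1$ satisfies $a\circ a=a$. In particular $o\circ o=o$, and then $a\circ a=-2a$ by Lemma \ref{manin}. We obtain
\begin{equation}\label{fixed}
\sigma_1a=a\quad\Rightarrow\quad 3a=o.
\end{equation}

Now let $\tau$ be one of $\sigma_1\sigma_2\sigma_3^{-1}$ and $\sigma_3\sigma_2^{-1}$. Write a vector representing $p$ as a sum of three eigenvectors of $\tau$, for the eigenvalues $1,\omega,\omega^2$. They span a plane on which the equation of $S$ reads
$$
A_0t_0^3+A_1t_1^3+A_2t_2^3=0.
$$
Each $A_j$ is the value at $p$ of a nonzero cubic form which omits some variables, so $A_j\ne0$. The automorphism $\tau$ has no fixed point on this smooth cubic curve, hence it acts there as a translation. Consequently the chord through $p$ and $\tau^2p$ and the tangent at $\tau p$ have the same residual point. By Lemma \ref{operation}, we get $x\circ\tau^2x=\tau x\circ\tau x$, that is
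$$
\tau^2x=x\circ(\tau x\circ\tau x),
$$
for every class $x$. So $\tau^2x$ lies in the group generated by $o,x,\tau x$, where it equals $2\tau x-x$. Applying the same identity to $\tau x$, we find in this group
$$
x=\tau^3x=2\tau^2x-\tau x=3\tau x-2x.
$$
This says that $3x$ is fixed by $\tau$. The product of our two choices of $\tau$ is $\sigma_1$, so $3x$ is fixed by $\sigma_1$, and (\ref{fixed}) gives $9x=o$.

(ii) Let $p$ be an $L$-point of $S$. Its tangent hyperplane contains an $L$-point $q$ of the given line, and $[q]=o$. If $p=q$, or if the line $pq$ lies in $S$, then $[p]=o$. Otherwise this line cuts out $2p+q$, and (\ref{chord}) gives $2[p]=o$. Together with (i), this yields $[p]=o$.
\end{proof}

\section{Retractions}\label{retractions}

We now convert a chain of rational curves on a cubic into a retraction. The point is that the function field of a cubic is a quadratic extension of a rational field, and that the chord through two conjugate points has a rational third point.

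\begin{pro}\label{retract}
Let $S$ be a smooth cubic hypersurface of dimension $N\ge2$ over a field $K$. If $S$ is universally $R$-trivial, then it is retract rational over $K$.
\end{pro}

We first set up the notation. By assumption, $S$ has a $K$-point $p_*$. Projecting from it, we may write
$$
K(S)=K(t_1,\dots,t_N)(\theta),\qquad \theta^2=\delta\in K(t_1,\dots,t_N),
$$
where $\delta$ is not a square. A smooth cubic hypersurface of dimension at least two with a $K$-point is unirational over $K$ \cite{Ko}, so we also have a dominant rational map $\varphi:\A^M\dra S$. We introduce two $M$-tuples $\alpha,\beta$ of new variables, and set
$$
K':=K(t_1,\dots,t_N,\alpha,\beta),\qquad L:=K'(\theta),\qquad a:=\varphi(\alpha+\theta\beta)\in S(L).
$$
A bar denotes the conjugation of $L$ over $K'$; it preserves $K(S)$. The $2M$ entries of $\alpha\pm\theta\beta$ are algebraically independent over $K(S)$. Hence $(a,\bar a)$ is a generic point of $S\times S$ over $K(S)$.

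We call a pair of points of $S$ \emph{good} if they are distinct and their chord is not contained in $S$. On the open set of good pairs, $\mu$ is a symmetric morphism. With one more variable $s$, we view the points of $S(L(s))$ as morphisms $\p^1_L\to S_L$. We call $p\in S(L)$ \emph{liftable} if $p=P(\theta)$ for some $P\in S(K'(s))$.

\begin{lemma}\label{lift}
(i) The points $p_*$ and $a$ are liftable.

(ii) If $p$ is liftable, so is $\bar p$.

(iii) If $(p,q)$ is a good pair of liftable points, then $\mu(p,q)$ is liftable.

(iv) If $p,q\in S(L)$ are directly linked and $(p,\bar q)$ is good, then $\mu(p,\bar q)$ is liftable.
\end{lemma}

\begin{proof}
For (i), take the constant $p_*$ and the point $\varphi(\alpha+s\beta)$. For (ii), replace $P(s)$ by $P(-s)$. For (iii), apply $\mu$ to the two lifts, which form a good pair since their values at $\theta$ do.

For (iv), choose $H\in S(L(s))$ with $H(\theta)=p$ and $H(-\theta)=q$. Let $\bar H$ be obtained by conjugating the coefficients of $H$. Then $\bar H(\theta)=\bar q$, so the pair $(H,\bar H)$ is good. As $\mu$ is symmetric, $P:=\mu(H,\bar H)$ is invariant under conjugation. Thus it belongs to $S(K'(s))$, and $P(\theta)=\mu(p,\bar q)$.
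\end{proof}

\begin{proof}[Proof of Proposition \ref{retract}]
Let $\eta$ be the generic point of $S$. We have a chain
$$
\eta=p_0,\ p_1,\ \dots,\ p_l=p_*
$$
of $K(S)$-points, each directly linked to the next over $K(S)$. We put it in general position by setting $q_i:=\mu(p_i,a)$. The pairs $(p_i,a)$ are good, so applying $\mu(-,a)$ to a curve which links $p_i$ to $p_{i+1}$ shows that $q_i$ and $q_{i+1}$ are directly linked over $L$.

For any $K(S)$-point $p$, the map $\mu(p,-)$ is a birational involution of $S$ over $K(S)$. Since $\bar q_{i+1}=\mu(\bar p_{i+1},\bar a)$, the pair $(q_i,\bar q_{i+1})$ is again a generic point of $S\times S$. Its chord therefore cuts out three distinct points, and
$$
q_i=\mu\big(\mu(q_i,\bar q_{i+1}),\ \bar q_{i+1}\big),
$$
where both pairs are good. By Lemma \ref{lift}, if $q_{i+1}$ is liftable, so is $q_i$. Now $q_l=\mu(p_*,a)$ is liftable, hence so is $q_0$. The points $\eta,a,q_0$ are distinct and cut out by a line, so $\eta=\mu(q_0,a)$ is liftable too.

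Write $\eta=P(\theta)$, and view $P$ as a rational map $\A^{N+2M+1}\dra S$ over $K$, in the coordinates $t,\alpha,\beta,s$. The functions $t,\alpha,\beta,\theta$ define a rational map
$$
\kappa:S\times\A^{2M}\dra\A^{N+2M+1}.
$$
It sends the generic point to the point with local ring $K'[s]_{(s^2-\delta)}$. This point has codimension one, so $P$ is defined there. The equality $P(\theta)=\eta$ says that $P\kappa$ is the first projection. Restricting $\kappa$ to $S\times\{c\}$, for a general $K$-point $c$ of $\A^{2M}$, we obtain the required factorization of the identity.
\end{proof}

\section{Reflections}\label{reflections}

In this section, $V$ is a smooth quartic double space $u^2=f$ of dimension $n\ge2$ over $L$. We call a line $\ell\subset\p^n$ \emph{transversal} if $f$ has four distinct zeros on it. Its preimage $E_\ell\subset V$ is then a smooth curve of genus one.

Let $\Sigma$ be the variety of triples $(\ell,p,q)$ with $\ell$ transversal and $p,q\in E_\ell$. It is smooth, and it maps birationally to $V\times V$. The point $2p-q$ of $E_\ell$ does not depend on a choice of origin, and it defines a morphism $\Sigma\to V$ (see also \cite[\S3]{DKZ}). So we are again in the situation of Lemma \ref{operation}. We obtain an operation $*$ on $\cl V$ such that
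\begin{equation}\label{reflect}
[p]*[q]=[2p-q]\quad\text{for every $L$-point $(\ell,p,q)$ of $\Sigma$}.
\end{equation}
It satisfies
\begin{equation}\label{rules}
a*a=a,\qquad a*(a*b)=b.
\end{equation}
For the first rule, apply Lemma \ref{operation} to $(\ell,p,p)$, where $p$ is the generic point of $V$ and $\ell$ is a transversal line through its image. For the second, apply it to $(\ell,p,2p-q)$, where $(p,q)$ is the generic point of $V\times V$. In the same way, $*$ is preserved by any automorphism of $V$ lying over an automorphism of $\p^n$. Recall that $m(a)=(\iota a)*a$.

From now on in this section, we assume $f=f_1+f_2+f_3$, where the $f_i$ are forms in disjoint nonempty sets of variables. Let $\rho_i$ change the signs of the variables of $f_i$, and fix $u$ and the other variables. The involutions $\iota,\rho_1,\rho_2,\rho_3$ commute with each other, hence with $m$. Since $u$ has weight two, we have $\rho_1\rho_2=\rho_3$ on $V$.

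\begin{lemma}\label{sign}
For each $i$ and each $a\in\cl V$, we have $(\rho_ia)*a=m(a)$.
\end{lemma}

\begin{proof}
Let $p$ be the generic point of $V$. Write its image in $\p^n$ as $v'+v''$, where $v'$ collects the variables of $f_i$ and $v''$ the others. Over the line $\ell$ of points $sv'+tv''$, the curve $E_\ell$ has equation
$$
u^2=f(v')s^4+f(v'')t^4.
$$
Both coefficients are nonzero, so $\ell$ is transversal. The involution $\rho_i\iota$ acts on $E_\ell$ by $(s,t,u)\mapsto(-s,t,-u)$. A fixed point would satisfy $st=u=0$, so there is none. Hence $\rho_i\iota$ is the translation by a point of order two. It sends $\iota p$ to $\rho_ip$, and therefore
$$
2\rho_ip-p=2\iota p-p
$$
on $E_\ell$. We conclude by applying Lemma \ref{operation} to the two rational maps $V\dra\Sigma$ given by $(\ell,\rho_ip,p)$ and $(\ell,\iota p,p)$.
\end{proof}

\begin{pro}\label{kernel}
Let $e\in\cl V$ be fixed by $\iota$ and by the $\rho_i$. Then $m(a)=e$ implies $a=e$.
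\end{pro}

\begin{proof}
Let $\gamma$ be one of $\iota,\rho_1,\rho_2,\rho_3$. It preserves the set $m^{-1}(e)$. Let $a$ be in this set. Lemma \ref{sign}, or the definition of $m$ if $\gamma=\iota$, applied to $\gamma a$ gives
$$
e=m(\gamma a)=(\gamma^2a)*(\gamma a)=a*(\gamma a).
$$
By (\ref{rules}), it follows that $\gamma a=a*e$. The right-hand side does not depend on $\gamma$, so our four involutions agree on $m^{-1}(e)$. Hence
$$
\iota a=\rho_3a=\rho_1\rho_2a=\iota^2a=a,
$$
and finally $e=(\iota a)*a=a*a=a$.
\end{proof}

\section{The examples}\label{examples}

It remains to prove Theorem \ref{main}. The binary form $y(x^3+y^3)$ has distinct roots, and a sum of nonsingular forms in disjoint sets of variables is nonsingular. So the varieties in the theorem are smooth. We treat the two parts in turn, with $k$ and $h$ as in the statement.

\begin{pro}
The variety $V$ defined by $u^2=f_0+h(z)$ is universally $R$-trivial.
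\end{pro}

\begin{proof}
We take $L:=k(V)$, and let $p=(x,y,z,u)\in V(L)$ be the generic point. Let $\varepsilon$ be the $k$-point of $V$ whose only nonzero coordinate is $x_1$, and let $e$ be its class. By Lemma \ref{generic}, it is enough to show $[p]=e$.

We first prove $m(m[p])=e$. The elements $y_1,y_2,y_3$ and $c:=y_1^4+y_2^4+y_3^4+h(z)$ of $L$ are nonzero. So the cubic threefold
$$
S:\quad U^2T=y_1X_1^3+y_2X_2^3+y_3X_3^3+cT^3
$$
over $L$ is smooth. Let $\varepsilon'$ be its point whose only nonzero coordinate is $U$. Proposition \ref{nine} (i) applies to $S$, with origin $[\varepsilon']$. Multiplying the equation by $T$, we see that
$$
j(X_1,X_2,X_3,T,U):=(X_1,X_2,X_3,\ Ty,\ Tz,\ UT)
$$
defines a rational map $j:S\dra V_L$.

The plane $X_2=x_2T$, $X_3=x_3T$ cuts $S$ along the curve
$$
C:\quad U^2T=y_1X_1^3+c'T^3,\qquad c':=c+y_2x_2^3+y_3x_3^3\ne0,
$$
which is a smooth Weierstrass cubic with origin $\varepsilon'$. On the line $\ell$ of points $(X_1,x_2T,x_3T,Ty,Tz)$, our quartic form equals $T(y_1X_1^3+c'T^3)$, so $\ell$ is transversal. The map $j$ identifies the affine parts $T=1$ of $C$ and $E_\ell$. It thus induces an isomorphism $C\to E_\ell$, which sends $\varepsilon'$ to $\varepsilon$, and some $L$-point $p'$ to $p$.

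We take $\varepsilon$ as origin on $E_\ell$. Then $\iota$ acts as $-1$, and (\ref{reflect}) gives $m[q]=[-3q]$ for every $q\in E_\ell(L)$. Hence $m(m[p])=[9p]$. On the other hand, $9p'$ is obtained from $p'$ and $\varepsilon'$ by chords and tangents of $C$. So (\ref{chord}) and Proposition \ref{nine} give
$$
[9p']=9[p']=[\varepsilon']\quad\text{in }\cl S.
$$
We apply $j_*$, and use Lemma \ref{functor} (ii) for the composite $C\to S\dra V_L$. This gives $[9p]=e$, as claimed.

Now we split our form as $f_1+f_2+f_3$, with $f_i:=y_i(x_i^3+y_i^3)$ for $i=1,2$. The point $\varepsilon$ is fixed by $\iota$ and by the $\rho_i$. Proposition \ref{kernel} gives first $m[p]=e$, and then $[p]=e$.
\end{proof}

\begin{pro}
The variety $V$ defined by $u^2=w^4+f_0+h(z)-h(z')$ is retract rational over $k$.
\end{pro}

\begin{proof}
We change coordinates by $z=\xi+\zeta$ and $z'=\xi-\zeta$. In the affine chart $y_1=1$, we project $V$ to the affine space $\A^{r+2}$ with coordinates $y_2,y_3,\zeta$, and we let $K$ be the function field of this space. Over $K$, we have
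$$
h(\xi+T\zeta)-h(\xi-T\zeta)=T\,G_3(\xi)+T^3G_1(\xi),
$$
where $G_1$ is a linear form and $G_3=2\sum_j\zeta_j\,\partial h/\partial z_j$ is a cubic form. Since $h$ is nonsingular, $G_3$ is the generic member of a linear system without base points. By Bertini's theorem, its partial derivatives vanish simultaneously only at $\xi=0$.

We set $U:=u-w^2$, so that $u^2-w^4=U^2+2Uw^2$. The generic fibre of our projection is then the affine part $T=1$ of the cubic hypersurface
$$
S:\quad U^2T+2Uw^2=\sum_{i=1}^3y_i(x_i^3+y_i^3T^3)+G_3(\xi)+T^2G_1(\xi)
$$
over $K$, with homogeneous coordinates $x_1,x_2,x_3,w,\xi,U,T$.

Let us check that $S$ is smooth. This holds where $T\neq0$, since $V$ is smooth and the characteristic is zero. At a singular point with $T=0$, the derivatives with respect to the $x_i$, to $\xi$, to $U$ and to $T$ give respectively $x_i=0$, $\xi=0$, $w=0$ and $U=0$. So there is no such point.

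The equation of $S$ has the shape required in Proposition \ref{nine}, the three cubes being those of $x_1,x_2,x_3$. Moreover $S$ contains the $K$-line
$$
U=0,\qquad \xi=0,\qquad x_i=-y_iT\quad(i=1,2,3),
$$
whose point $T=0$ satisfies $x_1=x_2=x_3=0$. Applying Proposition \ref{nine} (ii) over every extension of $K$, we find that $S$ is universally $R$-trivial. By Proposition \ref{retract}, its identity factors as $S\dra\A^{M}_K\dra S$ for some $M$. These two maps are the generic fibres, over $\A^{r+2}$, of rational maps
$$
V\dra\A^{r+2}\times\A^{M}\dra V
$$
over $k$, whose composite is defined and is the identity.
\end{proof}

\end{document}
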